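# Optimal degree bounds for polynomial ideals over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case degree of syzygies over ℤ. For polynomials of degree $d$ in $N$ variables it is asymptotic to $2(d^2/2)^{2^{N-2}}$. The same asymptotic holds for Gröbner bases over any infinite field, which closes the gap between the known exponents $2^{N/2}$ and $2^N$. We prove the bound $d^{O(2^N)}(h+1)$ for ideal membership over ℤ, where $h$ is the height, and show that it is optimal. We solve Aschenbrenner's problem of finding doubly exponential degree and height bounds for Gröbner bases over ℤ. Over a field, we show that the exponent for syzygies and for Castelnuovo–Mumford regularity is at most a Fibonacci number. Thus linear equations require strictly larger degrees over $\mathbb Z[X]$ than over any $K[X]$.

## 1. Introduction

Let $X=(X_1,\dots,X_N)$ and $N,d\ge2$. The height of an integer polynomial is the logarithm of the largest absolute value of a coefficient. All $O$-constants are absolute. We study three quantities.

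- $\sigma_R(N,d)$ is the least $D$ such that the syzygies of any $f_1,\dots,f_n\in R[X]$ of degree $\le d$ are generated by vectors with entries of degree $\le D$.
- $\mathrm{gb}_K(N,d)$, for a field $K$, is the least $D$ such that every ideal of $K[X]$ generated in degree $\le d$ has a Gröbner basis of degree $\le D$ for every monomial order.
- $\gamma(N,d)$ is the least real number with the following property. If $f_0,\dots,f_n\in\mathbb Z[X]$ have degree $\le d$ and height $\le h$, and $f_0\in(f_1,\dots,f_n)$, then $f_0=\sum g_if_i$ with $\deg g_i\le\gamma(N,d)(h+1)$.

### Previous results

Over a field, Hermann's method [H] gives the bound $(2d)^{2^N}$ for syzygies and membership; see [A1, §3]. Lazard [L1, L2] lowered the growth of the exponent to $(\sqrt3)^N$, up to lower-order factors. The Gröbner basis bounds of Dubé [D] and Mayr–Ritscher [MR] have exponents of order $2^N$. So does the regularity bound $(2d)^{2^{N-1}}$ of Galligo, Giusti and Caviglia–Sbarra; see [BM, CaS]. The known lower bounds descend from Mayr–Meyer [MM]. The best we know is Yap's $d^{2^{(1/2-o(1))N}}$ [Y].

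Over ℤ, Aschenbrenner [A1] proved that $\sigma_{\mathbb Z}$ and $\gamma$ are at most $(2d)^{2^{O(N\log N)}}$. For extensions to other rings see [A2, No]. His paper ends with the problem of proving doubly exponential degree and height bounds for Gröbner bases over ℤ. The only general bounds we know for these are of Ackermann type [GM].

### New results

Let $\Phi_1=\Phi_2=1,\ \Phi_3=2,\dots$ be the Fibonacci numbers, and let $\varphi=(1+\sqrt5)/2$.

**Theorem A.** *Let $R$ be ℤ, or any Prüfer domain that is not a field. Let $K$ be an infinite field.*

1. *For fixed $N$, as $d\to\infty$,*
$$\sigma_R(N,d)\ \sim\ \mathrm{gb}_K(N,d)\ \sim\ 2\,(d^2/2)^{2^{N-2}}.$$
*The lower bounds are attained by three and by two polynomials, respectively.*
2. *Both quantities are always at most $(d+1)^{2^{N-1}}+d$. For large $N$ and every $d\ge2$, both are at least $d^{2^{N-O(\sqrt N)}}$.*

The upper bound for $\mathrm{gb}_K$ is essentially known [D, MR]. The upper bound for $\sigma_R$ and the lower bounds for general $N$ are new.

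**Theorem B.** *We have $\gamma(N,d)\le(d+1)^{2^{N-1}+O(N^2\varphi^N)}$. Conversely, $\gamma(N,d)\ge\lfloor d/4\rfloor^{2^{N-5}}$ for $N\ge7$ and $d\ge4^N$.*

A *strong Gröbner basis* of an ideal of $\mathbb Z[X]$ is a finite subset such that the leading term (with its coefficient) of every nonzero element of the ideal is divisible by the leading term of a member.

**Theorem C.** *For every monomial order, an ideal of $\mathbb Z[X]$ generated by polynomials of degree $\le d$ and height $\le h$ has a strong Gröbner basis of degree at most*
$$D=\big((2d)^{O(N)}(h+1)\big)^{2^N}$$
*and height at most $D^{O(N)}$. Such a basis can be computed in doubly exponential time.*

**Theorem D.** *Let $K$ be any field. A homogeneous ideal of $K[x_0,\dots,x_N]$ generated in degrees $\le d$ has regularity at most $(4d)^{\Phi_N}$, and*
$$\sigma_K(N,d)\le(4d)^{\Phi_N}.$$
*Ideal membership for polynomials of degree $\le d$ in $K[X]$ has certificates of degree $d^{O(N\varphi^N)}$. Conversely, $\sigma_K(N,d)\ge\lfloor d/4\rfloor^{3^{\lfloor N/3\rfloor-1}}$ for $N\ge3$ and $d\ge4^N$.*

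So the exponent for syzygies grows at rate exactly $2$ over ℤ. Over a field the rate lies in $[3^{1/3},\varphi]$; the previous interval was $[\sqrt2,\sqrt3]$.

We do not determine the exact rate over fields or the optimal dependence on $h$ in Theorem C. Nor do we decide whether ideal membership over ℤ is in EXPSPACE.

### Notation

Given $f_1,\dots,f_n$, homogenize each to degree exactly $d$ in $S=R[x_0,\dots,x_N]$. This gives a map $F=S(-d)^n\to S$ with image $I$ and kernel $Z$. Its matrix in degree $t$, in the monomial bases, is the *Macaulay matrix*. Setting $x_0=1$ maps $I$ onto the original ideal and $Z$ onto its syzygies. We extend a monomial order to $S$ by comparing degrees first and dehomogenizations second. Gröbner bases of $I$, strong or not, then dehomogenize to Gröbner bases of the same kind.

## 2. The upper bounds in Theorem A

Let $S=K[x_0,\dots,x_N]$ with $K$ a field. In this section we allow $N=1$. Write $H_Q$ for the Hilbert function of a finite graded module $Q$, and write its Hilbert polynomial as
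$$P_Q(t)=\sum_{c=0}^Ne_c(Q)\binom{t+N-c}{N-c}.$$

**Gotzmann's theorem** ([Go]; [BH, §4.3]). *For a homogeneous ideal $J$ there is a unique expression $P_{S/J}(t)=\sum_{j=0}^{s-1}\binom{t-j+a_j}{a_j}$ with $a_0\ge\dots\ge a_{s-1}\ge0$. The saturation of $J$ is $s$-regular.*

For $J\ne0$ put $b_c(J)=\#\{j:a_j\ge N-c\}$, so that $b_0=0$ and $b_N=s$. Put $b_c(0)=0$. For $J\ne0$, comparing the polar parts of Hilbert series at $u=1-z=0$ gives
$$\sum_ce_c(S/J)u^c\equiv\sum_{c=1}^Nu^c\sum_{b_{c-1}\le j<b_c}(1-u)^j\pmod{u^{N+1}}.$$
Hence, for every $J$ and $1\le k\le N$,
$$e_k(S/J)=b_k+\sum_{c=1}^{k-1}(-1)^{k-c}\binom{b_c+1}{k-c+1}.\tag{1}$$
Comparing $J$ with its saturation also gives:

**(G)** $H_{S/J}(t)\ge P_{S/J}(t)$ for $t\ge b_N(J)$. If $T\ge b_N(J)$ and equality holds for all $t\ge T$, then $J$ is generated in degrees $\le T$.

Define $\beta_0=0$ and
$$\beta_k=\binom{d+k-1}{k}+\sum_{1\le c<k,\ k-c\text{ odd}}\binom{\beta_c+1}{k-c+1}.$$
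Then $\beta_1=d$ and $\beta_2=d^2+d$. By induction,
$$\beta_k<(d+1)^{2^{k-1}}\quad(k\ge1),\qquad \beta_k\sim2(d^2/2)^{2^{k-2}}\quad(k\ge2,\ d\to\infty).\tag{2}$$
Indeed, for $k\ge3$ the first term is at most $\frac13(d+1)^{2^{k-1}}$, and the sum is at most $(\frac1{2!}+\frac1{4!}+\cdots)(d+1)^{2^{k-1}}$. Only the term $c=k-1$ has degree $2^{k-1}$ in $d$.

The next lemma adapts an idea of Dubé [D]: bound an ideal and its quotient together.

**Lemma 2.1.** *Suppose that finitely many homogeneous ideals $J_i$ satisfy $\sum_iH_{S/J_i}(t)=\binom{t+d+N}{N}$ for all $t\ge0$. Then $b_k(J_i)\le\beta_k$ for all $k$, and $H_{S/J_i}(t)=P_{S/J_i}(t)$ for $t\ge\beta_N$. Each $J_i$ is generated in degrees $\le\beta_N$.*

*Proof.* Vandermonde's identity gives $\sum_ie_k(S/J_i)=\binom{d+k-1}{k}$. Solve (1) for $b_k$, discard the negative terms, and sum over $i$. Since $b\mapsto\binom{b+1}{r}$ is superadditive for $r\ge2$, induction gives $\sum_ib_k(J_i)\le\beta_k$. For $t\ge\beta_N$ the inequalities in (G) add up to an equality. So each is an equality, and (G) gives the last assertion. ∎

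**Corollary 2.2.** *Let $Q,Q'$ be finite graded modules over polynomial rings in $x_0,\dots,x_N$, possibly over different fields. Suppose both are generated in degree $d$, and $H_Q(t)+H_{Q'}(t)=\binom{t+N}{N}$ for all $t\ge d$. Then:*

- *(a) In any presentation $Q=S(-d)^n/U$, the module $U$ is generated by vectors with entries of degree $\le\beta_N$.*
- *(b) $H_Q(t)=P_Q(t)$ for $t\ge d+\beta_N$.*
- *(c) Every element of $Q$ killed by a power of $x_0$ is killed by $x_0^{\beta_N}$.*

*Proof.* Order the monomials of $S(-d)^n$ by the degree reverse lexicographic order with $x_0$ smallest, breaking ties by position. Do the same for a presentation of $Q'$. Lemma 2.1 applies to the components of the two initial modules and gives (a) and (b).

As in [BS], a homogeneous vector is divisible by $x_0^e$ exactly when its leading term is. Thus $\mathrm{in}(U:x_0^e)=\mathrm{in}(U):x_0^e$. This is constant for $e\ge\beta_N$, which gives (c). ∎

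Part (b) also holds for $N=0$, since then $H_Q$ and $H_{Q'}$ are nonincreasing for $t\ge d$.

**Proof of the upper bounds in Theorem A.** Generation of $Z$ in bounded degree can be checked locally. So let $R$ be a valuation ring with maximal ideal $\mathfrak m$. Each $I_t$ is finitely generated and torsion-free, hence free. Therefore $Z_t$ is a direct summand of $F_t$, and $Z/\mathfrak mZ$ is the module of relations of $I/\mathfrak mI$. Apply Corollary 2.2(a) with
$$Q=I/\mathfrak mI,\qquad Q'=(S/I)_{\ge d}\otimes\operatorname{Frac}R.\tag{3}$$
Nakayama's lemma in each degree gives $\sigma_R(N,d)\le\beta_N$.

Over a field, take $Q=(S/\mathrm{in}\,I)_{\ge d}$, presented by the monomials of degree $d$, and $Q'=I$. This gives $\mathrm{gb}_K(N,d)\le d+\beta_N$. Now use (2). ∎

## 3. The lower bounds in Theorem A

A general projection of a codimension-two variety of degree $E$ has a double locus of codimension two, typically of degree about $E^2/2$. We iterate this using Green's partial elimination ideals [Gr]. Conca–Sidman [CoS] used one such step for space curves, and Ahn–Kwak–Song [AKS] used two for certain surfaces. To continue through the singularities that arise, we track only linear components.

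Fix an infinite field $K$. Points and dimensions are taken over $\bar K$. For an ideal $J\subset K[X_1,\dots,X_n]$, let $\mathrm{lex}(J)$ be the largest degree of a minimal generator of its lexicographic initial ideal. Put
$$J_1=\{a\in K[X_2,\dots,X_n]:\ aX_1+b\in J\text{ for some }b\in K[X_2,\dots,X_n]\}.$$
A monomial $\mu$ lies in $\mathrm{in}(J_1)$ exactly when $X_1\mu\in\mathrm{in}(J)$. Hence
$$\mathrm{lex}(J)\ge\mathrm{lex}(J_1)\ge\mathrm{lex}(J')\quad\text{whenever }J_1=\psi J'\text{ with }\psi\ne0.\tag{4}$$

A *flat* is an affine subspace of codimension two. It is *simple* for $J$ if $J$ equals the ideal of the flat at its generic point.

Suppose $V(J)$ has codimension at least two. A *configuration* for $J$ is a graph whose vertices are nonconstant, pairwise nonproportional affine-linear forms over $K$. We require that each edge $\{l,l'\}$ defines a simple flat $V(l,l')$, and that distinct edges define distinct flats. The configuration has *type* $(D,\epsilon,\theta)$ if:

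- it has $D$ vertices and at least $(1-\theta)D^2/2$ edges;
- every proper subspace of the $(n+1)$-dimensional space of affine-linear forms contains at most $\epsilon D$ vertices.

**Lemma 3.1.** *Let $n\ge3$ and $\theta<1$. Suppose $J$ has a configuration of type $(D,\epsilon,\theta)$ with $E$ edges. After a linear change of coordinates, $J_1=\psi J'$, where $\psi\neq0$ and $J'$ has a configuration of type*
$$\Big(E,\ \frac{\epsilon}{1-\theta},\ \frac{3\epsilon}{(1-\theta)^2}\Big).$$

*Proof.* Take the $X_1$-axis in a general direction, and let $\pi$ be the projection along it. Then $J$ contains a polynomial monic in $X_1$. Every vertex involves $X_1$; scale it so that $X_1$ has coefficient $1$. The map $\pi$ sends $V(l,l')$ isomorphically onto the hyperplane $V(l-l')$. By generality these hyperplanes are distinct for distinct edges. The forms $l-l'$, one for each edge, are the new vertices.

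Call two edges $\{l_1,l_2\}$ and $\{l_3,l_4\}$ *skew* if $l_1,\dots,l_4$ are linearly independent. Join two new vertices when the corresponding edges are skew.

*The new flats.* Let $\Lambda,\Lambda'$ be the flats of two skew edges. No hyperplane contains both, and $\dim(\Lambda\cap\Lambda')\le n-4$, where negative dimension means empty. Their direction spaces differ, so by generality $\pi\Lambda$ and $\pi\Lambda'$ are not parallel. Thus $\Gamma=\pi\Lambda\cap\pi\Lambda'$ is a flat of dimension $n-3$.

Call a pair of distinct points $(y,y')\in\Lambda\times\Lambda'$ *bad* in any of these cases:

- $J$ differs from the ideal of $\Lambda$ at $y$;
- $J$ differs from the ideal of $\Lambda'$ at $y'$;
- the line $yy'$ contains a third point $z$ of $V(J)$.

The first two cases give sets of dimension at most $2n-5$, by simplicity. If only the third occurs, then $y\notin\Lambda'$ and $y'\notin\Lambda$, so $z\notin\Lambda\cup\Lambda'$. For fixed $z$, the point $y$ lies in the intersection of $\Lambda$ with the hyperplane spanned by $z$ and $\Lambda'$. This intersection has dimension at most $n-3$, and $y$ determines $y'$. Since $\dim V(J)\le n-2$, the bad pairs form a set of dimension at most $2n-5$.

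The bad pairs with a given general direction in $\mathbb P^{n-1}$ therefore form a set of dimension at most $n-4$. So a general point $o\in\Gamma$ has distinct preimages $y\in\Lambda$ and $y'\in\Lambda'$ that do not form a bad pair. In particular, $\Gamma$ determines $\{\Lambda,\Lambda'\}$.

*Simplicity.* Let $\mathcal O$ be the local ring of $\mathbb A^{n-1}$ at $o$. The ring $\mathcal O[X_1]/J$ is finite over $\mathcal O$, and its maximal ideals are $y$ and $y'$. Hence $J\mathcal O[X_1]=(l_1,l_2)\cap(l_3,l_4)$.

Write $l_1=X_1-\xi$ and $l_3=X_1-\xi'$. Then $\xi-\xi'$ is a unit of $\mathcal O$. A polynomial $aX_1+b$ lies in $J\mathcal O[X_1]$ exactly when
$$a\xi+b\in(l_1-l_2)\quad\text{and}\quad a\xi'+b\in(l_3-l_4).$$
Thus $J_1\mathcal O=(l_1-l_2,\ l_3-l_4)$, the ideal of $\Gamma$.

The ideal $J_1$ contains $J\cap K[X_2,\dots,X_n]\ne0$. Let $\psi$ be its greatest common divisor, and write $J_1=\psi J'$. Then $V(J')$ has codimension at least two. Also $\psi$ is a unit at $o$, so $\Gamma$ is simple for $J'$.

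*Counting.* Let $\Pi$ be a proper subspace of the affine-linear forms in $X_2,\dots,X_n$. If $l-l'\in\Pi$, then $l'$ lies in the proper subspace $\Pi+Kl$. So $\Pi$ contains at most $\epsilon D^2/2\le\epsilon E/(1-\theta)$ new vertices.

There are at most $3\epsilon D^4$ dependent ordered quadruples of old vertices. So at most $3\epsilon D^4/4\le3\epsilon E^2/(1-\theta)^2$ ordered pairs of edges, equal pairs included, fail to be skew. ∎

For $\alpha\in K^\times$ put $l_\alpha=1+\alpha X_1+\dots+\alpha^nX_n$. Any $n+1$ of these forms are linearly independent.

**Proposition 3.2.** *Let $n\ge2$ and $q\ge48n^2$. Let $A,A'\subset K^\times$ be disjoint sets of size $q$. Suppose $V(J)$ has codimension two and every flat $V(l_\alpha,l_{\alpha'})$ with $\alpha\in A$, $\alpha'\in A'$ is simple for $J$. After a linear change of coordinates,*
$$\mathrm{lex}(J)\ \ge\ 2\Big(\big(1-\tfrac{24n}{q}\big)\tfrac{q^2}{2}\Big)^{2^{n-2}}\ \ge\ (q/2)^{2^{n-1}}.$$

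*Proof.* The complete bipartite graph is a configuration of type $(2q,\frac n{2q},\frac12)$ with $E_0=q^2$ edges. Apply Lemma 3.1 a total of $n-2$ times.

Put $\theta=24n/q\le1/(2n)$. After one step the parameters are $\epsilon_1=n/q$ and $\theta_1=6n/q$. Inductively, $\epsilon_k\le(n/q)(1-\theta)^{1-k}\le2n/q$ and $\theta_k\le\theta$. The numbers of edges thus satisfy $E_k\ge(1-\theta)E_{k-1}^2/2$. So $E_{n-2}$ is at least the claimed bound.

The last ideal is in two variables and has finitely many zeros, at least $E_{n-2}$ of them. A final linear change makes their last coordinates distinct. Its initial ideal then has a minimal generator $X_n^e$ with $e\ge E_{n-2}$.

A change of $X_2,\dots,X_n$ commutes with forming $J_1$. So the successive changes combine into one, and (4) applies at every step. ∎

**Large degree.** Take $n=N$, $q=d$ and $J=(\prod_{\alpha\in A}l_\alpha,\ \prod_{\alpha\in A'}l_\alpha)$. The flats are simple because any three of the forms are independent. This gives the lower bound for $\mathrm{gb}_K$ in Theorem A(1).

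**Arbitrary degree.** Take the least $s\ge2$ with $q=d^s\ge48n^2$. Choose $A=C_1+\dots+C_s$, where $|C_i|=d$ and all sums are distinct and nonzero. Choose a disjoint set $A'$ of the same kind.

Introduce variables $\xi_i$ with equations $\prod_{c\in C_i}(\xi_i-c)=0$, and put $\alpha=\sum\xi_i$. Let $b=\lceil\sqrt{n+1}\,\rceil$, $X_0=1$, and $X_i=0$ for $i>n$. Then
$$l_\alpha=\sum_{i<b}(\alpha^b)^i\sum_{j<b}\alpha^jX_{ib+j}.$$
Introduce variables for $\alpha,\dots,\alpha^b$ and for the $b$ steps of Horner's rule in $\alpha^b$. Each is defined by an equation of degree at most two. Set the last one equal to zero. Do the same for $A'$.

The resulting ideal has generators of degree $\le d$ in $n+O(\sqrt n)$ variables. Its quotient ring is $\prod K[X]/(l_\alpha,l_{\alpha'})$, so eliminating the new variables gives $J=\bigcap(l_\alpha,l_{\alpha'})$. Put the new variables first in the lexicographic order. Proposition 3.2 gives a minimal generator of the initial ideal of degree at least $(q/2)^{2^{n-1}}\ge d^{2^{n-1}}$. This proves the lower bound for $\mathrm{gb}_K$ in Theorem A(2).

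The next lemma completes the proof of Theorem A.

**Lemma 3.3.** *Let $R$ be a domain that is not a field, with fraction field $K$. Let $J\subset K[X]$ be generated by $r$ polynomials of degree $\le d$. There are $r+1$ polynomials of degree $\le d$ in $R[X]$ whose syzygies cannot be generated in degree less than $\mathrm{lex}(J)$.*

*Proof.* Let $\mathcal G$ be the reduced lexicographic basis of $J$, and let $\mathfrak m$ be a maximal ideal of $R$. Choose $0\ne\varpi\in\mathfrak m$ that multiplies all coefficients of $\mathcal G$ into $\mathfrak m$. Choose weights $w_i\in\mathbb N$ so that in each member of $\mathcal G$ the leading monomial has strictly largest weight.

Substitute $\varpi^{-w_i}X_i$ for $X_i$, and make the members of $\mathcal G$ monic again. Now $\mathcal G\subset R[X]$, and all nonleading coefficients lie in $\mathfrak m$. By division, $\mathcal G$ generates $J^c=J\cap R[X]$. So the image of $J^c$ modulo $\mathfrak m$ is generated by the leading monomials of $\mathcal G$.

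Scale the transformed generators to $f_1,\dots,f_r\in R[X]$. Choose $0\ne a\in R$ with $a\mathcal G\subset(f_1,\dots,f_r)R[X]$. Then $(f_1,\dots,f_r):a=J^c$. Hence the last coordinates of any generators of the syzygies of $f_1,\dots,f_r,a$ generate $J^c$. Reduce them modulo $\mathfrak m$. A monomial ideal generated by polynomials of degree $\le D$ is generated by monomials of degree $\le D$, and the lemma follows. ∎

## 4. The upper bounds in Theorem D

We may assume that $K$ is infinite. A *system* over $S=K[x_1,\dots,x_n]$ is a degree-preserving map $A:F\to F'$ of finite graded free modules, with bases in nonnegative degrees and matrix entries of degree $\le d$. Write $e_j$ for the basis of $F$, and put $Z=\ker A$. The system has *size* $(m,\rho)$ if:

- $\operatorname{rank}F'\le m$, and $\deg e_j\le\rho$ for all $j$;
- the homogeneous elements of $Z$ of degree $\le\rho$ span $Z\otimes\operatorname{Frac}S$.

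**Lemma 4.1.** *Let $A$ have size $(m,\rho)$, and put $B=K[x_2,\dots,x_n]$. After a linear change of coordinates, $Z=Z^0\oplus Z^1$ as graded $B$-modules. Here $Z^0$ is a free $S$-submodule generated in degree $\rho$, and $Z^1$ is the kernel of a system over $B$ of size $(m\rho,\ \rho+2md)$.*

The decomposition is Hermann's elimination step. The gain is that the new value of $\rho$ involves the *old* value of $m$.

*Proof.* Choose $z_1,\dots,z_q\in Z_\rho$ forming a basis of $Z\otimes\operatorname{Frac}S$, and put $Z^0=\bigoplus Sz_i$. At a general point $o$, the vectors $z_i(o)$ form a basis of $\ker A(o)$. Choose coordinates with $o=(1,0,\dots,0)$.

Give $bx_1^ke_j$, for $b\in B$, the weight $k+\deg e_j$, and do likewise in $F'$. The map $A$ does not increase weights. Suppose $z\in Z$ has top weight $w\ge\rho$, with top part $\sum b_jx_1^{w-\deg e_j}e_j$. Then $A(o)b=0$, so $b=\sum c_iz_i(o)$ with $c_i\in B$. Subtracting $\sum c_ix_1^{w-\rho}z_i$ lowers the top weight. Every nonzero element of $Z^0$ has top weight at least $\rho$.

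Thus $Z=Z^0\oplus Z^1$, where $Z^1$ is the kernel of the restriction of $A$ to the parts of $F$ and $F'$ of weight $<\rho$. This restriction is a system over $B$. Its bases lie in degrees $<\rho$, and its target has rank at most $m\rho$.

It remains to span $Z^1\otimes L$, where $L=\operatorname{Frac}B$. Choose a maximal set of independent rows of $A$. Let $\Delta_C$ be the nonzero maximal minors in these rows, indexed by column sets $C$ and divided by their greatest common divisor. They have degree at most $md$.

For $j\notin C$, Cramer's rule gives a homogeneous vector $v_{C,j}\in Z$, supported on $C\cup\{j\}$, whose $j$-th entry is $\Delta_C$. It has degree at most $md+\deg e_j$. Every $y=\sum y_je_j\in Z$ satisfies
$$\Delta_C\,y=\sum_{j\notin C}y_jv_{C,j}.$$

By Gauss's lemma the $\Delta_C$ are coprime in $L[x_1]$. So $\sum c_C\Delta_C=1$ with $c_C\in L[x_1]$. Reducing all but one of the $c_C$ modulo the remaining minor, we may assume $\deg_{x_1}c_C\le md$.

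For $y\in Z^1$ we have $\deg_{x_1}y_j<\rho-\deg e_j$. Therefore $y=\sum c_Cy_jv_{C,j}$ is an $L$-combination of elements $x_1^kv_{C,j}\in Z$ of degree at most $\rho+2md$. Apply the graded $B$-linear projection $Z\to Z^1$ to finish. ∎

**Proof of the upper bounds in Theorem D.** In the lemma, $Z/Z^0$ is finite over $B$. Its local cohomology is thus the same over $S$ and over $B$. Hence
$$\operatorname{reg}_SZ\le\max(\rho,\operatorname{reg}_BZ^1).$$
In two variables $Z$ is free, so size $(m,\rho)$ implies $\operatorname{reg}Z\le\rho$.

The generators of a homogeneous ideal in $N+1$ variables give a system of size $(m_0,\rho_0)=(1,2d)$, by the Koszul relations. Apply the lemma $N-1$ times, and put $\nu_c=4m_cd$. Then
$$\nu_{c+1}=\nu_c\rho_c,\qquad\rho_{c+1}=\rho_c+\nu_c/2.$$
Inductively $2\le\rho_c\le\nu_c/2$, so $\rho_{c+1}\le\nu_c$. It follows that $\rho_c\le(4d)^{\Phi_{c+1}}$ and $\nu_c\le(4d)^{\Phi_{c+2}}$. Thus $\operatorname{reg}Z\le\rho_{N-1}\le(4d)^{\Phi_N}=:r$. This bounds both the regularity of the ideal and $\sigma_K(N,d)$.

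If $f_0\in(f_1,\dots,f_n)$, the $f_0$-coordinates of the syzygies of $f_0,\dots,f_n$ of degree $\le r$ generate the unit ideal. By Kollár's Nullstellensatz [K], polynomials of degree $\le r$ that generate the unit ideal represent $1$ with coefficients of degree at most $(3r)^N$. So $f_0$ has a certificate of degree at most
$$a=(3r)^N+r=d^{O(N\varphi^N)}.\qquad∎\tag{5}$$

## 5. The upper bound in Theorem B

Let $S=\mathbb Z[x_0,\dots,x_N]$ and $M=S/I$. The number $W=e^h(d+1)^N$ bounds the sum of the absolute values of the coefficients of each $f_i$. So every minor of the Macaulay matrix in degree $t$ has absolute value at most
$$W^{(t+1)^N}.\tag{6}$$
This also bounds the order of the torsion subgroup of $M_t$.

Let $y\in M_d$ be the class of the homogenized $f_0$. By hypothesis, a power of $x_0$ kills $y$. By (5) over ℚ, the element $y'=x_0^ay$ is ℤ-torsion. Put $E=\lfloor(a+d+1)^N\log_2W\rfloor$, and localize at a prime $p$. By (6), $p^Ey'=0$.

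The map $\bar u\mapsto pu$ embeds $0:_Mp$ in $I/pI$. Apply Corollary 2.2(c) to the pair (3). It shows that $x_0^{\beta_N}$ kills every element of $0:_Mp$ that is killed by some power of $x_0$. By induction on $j$,
$$p^{E-j}x_0^{j\beta_N}y'=0\qquad(0\le j\le E).$$
Thus $x_0^{a+E\beta_N}y$ vanishes at every prime, and so it vanishes in $M$. Dehomogenizing gives a certificate of degree at most
$$a+E\beta_N\le(d+1)^{2^{N-1}+O(N^2\varphi^N)}(h+1).\qquad∎$$

## 6. Gröbner bases over ℤ

We show that the total $p$-adic valuation of the leading coefficients in degree $t$ is a polynomial in $t$ with small coefficients. This is in the spirit of the Knudsen–Mumford expansion [KM]. Gotzmann's theorem then bounds the degrees in which leading coefficients can change.

Let $V$ be a discrete valuation ring with uniformizer $p$. For a homogeneous ideal $J\subset V[x_0,\dots,x_k]$, let $\tau_J(t)$ be the length of the torsion submodule of $(V[x]/J)_t$. It equals the least valuation of a minor of the Macaulay matrix whose size is the rank.

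**Lemma 6.1.** *If $J$ is generated in degree $d$, then $\tau_J(t)$ agrees with a polynomial of degree $\le k$ for $t\ge d+\beta_k$.*

*Proof.* Put $J_j=J+p^jV[x]$. Apply Corollary 2.2(b) to $Q_j=(J_j/J_{j+1})_{\ge d}$ and $(J_{j+1}/pJ_j)_{\ge d}$. Their Hilbert functions add up to $\operatorname{rank}(J_j)_t=\binom{t+k}{k}$. If $p^e$ kills the torsion of $V[x]/J$, then $\tau_J(t)=\sum_{j<e}(H_{Q_j}(t)-H_{Q_e}(t))$ for $t\ge d$. ∎

Return to $I\subset S$ and $Z\subset F$ over ℤ. Order the monomials of $F$ first by position and then by the given order. For a monomial $\mu$ of $S$ (respectively $F$), let $a_\mu\ge0$ be the greatest common divisor of the leading coefficients of the elements of $I$ (respectively $Z$) with leading monomial $\mu$. Put $a_\mu=0$ if there are none. Fix a prime $p$, and set
$$w(t)=\sum v_p(a_\mu),$$
summed over the monomials of both $S_t$ and $F_t$ with $a_\mu\ne0$.

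**Lemma 6.2.** *For $t\ge\beta_N$,*
$$w(t+d)=\sum_{k=0}^Ne_k\binom{t+N-k}{N-k},\qquad\text{where }|e_k|\le(h+1)(2d)^{O(N2^k)}.$$

*Proof. Step 1: $w$ as a torsion length.* Choose integer weights $\omega_i$ for the variables and $c_i$ for the basis of $F$. We require that in each member of the reduced Gröbner bases of $I_{\mathbb Q}$ and $Z_{\mathbb Q}$, the leading monomial has strictly *smallest* weight. This is possible because a monomial order agrees with a weight order on any finite set. By homogeneity we may add constants so that $\omega_i\ge0$ and $c_i\le0$.

Consider the Plücker coordinates of the lattice $I_t$. Among the nonzero ones, the coordinate indexed by the leading monomials has strictly smallest total weight. A triangular basis shows that it equals $\pm\prod a_\mu$. The same holds for $Z_t$.

Consider a minor of the Macaulay matrix whose size is the rank, with rows $\mathcal B$ and columns $\mathcal C$. Since $F_t/Z_t\cong I_t$, it is, up to sign, the $\mathcal B$-coordinate of $I_t$ times the coordinate of $Z_t$ indexed by the complement of $\mathcal C$.

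For $\lambda\in\mathbb N$, let $I^\lambda\subset\mathbb Z_{(p)}[x]$ be generated by the forms
$$p^{-\lambda c_i}f_i(p^{\lambda\omega_0}x_0,\dots,p^{\lambda\omega_N}x_N).$$
Passing to these generators multiplies the minor by $p^{\lambda(\mathrm{wt}\,\mathcal B-\mathrm{wt}\,\mathcal C)}$. So for each $t$ there is an $s(t)$ with
$$\tau_{I^\lambda}(t)=w(t)+\lambda s(t)\quad\text{for all large }\lambda.$$
By Lemma 6.1, $\tau_{I^\lambda}$ agrees with a polynomial $P_\lambda$ of degree $\le N$ for $t\ge d+\beta_N$. Taking finite differences, the same holds for $w$ and $s$. Call their polynomials $P$ and $P'$. By interpolation, $P_\lambda=P+\lambda P'$ for all large $\lambda$.

*Step 2: generic linear sections.* Let $(u_{ij})_{0\le i,j\le N}$ be indeterminates. Extend scalars to the discrete valuation ring $V=\mathbb Z[u]_{(p)}$, and change coordinates by $x_i=\sum_ju_{ij}y_j$. Let $I^{\lambda,k}\subset V[y_0,\dots,y_k]$ be obtained by setting $y_{k+1}=\dots=y_N=0$. We claim that its torsion polynomial is $\nabla^{N-k}P_\lambda$, where $\nabla P(t)=P(t)-P(t-1)$.

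Let $T$ be the torsion of $M=V[x]/I^\lambda$, and write $\mathbf y=(y_{k+1},\dots,y_N)$. Modulo $p$, these linear forms have algebraically independent coefficients. So their higher Koszul homology vanishes in large degrees on every finite graded module defined over $\mathbb F_p$. This applies to the $p$-adic layers of $T$, hence to $T$. It also applies to $(M/T)/p$.

Since $M/T$ is free over $V$ in each degree, it follows that in large degrees $M/T$ has no higher Koszul homology and $(M/T)/\mathbf y$ is torsion-free. So in large degrees the torsion of $M/\mathbf yM$ is $T/\mathbf yT$, whose length is $\nabla^{N-k}P_\lambda(t)$. This proves the claim.

*Step 3: estimates.* Put $t_k=d+\beta_k$. By Lemma 6.1, $\nabla^{N-k}P_\lambda(t_k)$ is the least valuation of a rank-sized minor of the Macaulay matrix of $I^{\lambda,k}$ in degree $t_k$.

Each minor has the form $\sum_\alpha m_\alpha p^{\lambda n_\alpha}u^\alpha$, with integers $m_\alpha,n_\alpha$ independent of $\lambda$. The matrix has at most $(t_k+1)^k$ rows. For $\lambda=0$, the coefficients in each column have absolute values summing to at most $W(N+1)^d=:2^\eta$. Hence $v_p(m_\alpha)\le\eta(t_k+1)^k$ whenever $m_\alpha\neq0$.

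For large $\lambda$, the least valuation is one fixed function $v_p(m_\alpha)+\lambda n_\alpha$. Comparing constant terms gives
$$0\le\nabla^{N-k}P(t_k)=\sum_{c\le k}e_c\binom{\beta_k+k-c}{k-c}\le\eta(t_k+1)^k.$$
Therefore $|e_k|\le(t_k+1)^k(\eta+\sum_{c<k}|e_c|)$. Since $t_k+1\le(2d)^{2^k}$ and $\eta\le(h+1)(2d)^{O(N)}$, the bound follows by induction. ∎

Choose $Y=(h+1)(2d)^{O(N)}$, independent of $p$, so that
$$|e_k|\le Y^{2^k}/32\quad(k\ge0),\qquad\beta_k\le Y^{2^{k-1}}/16\quad(k\ge1).$$
For $j\in\mathbb N\cup\{\infty\}$, let $L_j$ be the monomial ideal spanned by the monomials $\mu$ of $S$ with $a_\mu\ne0$ and $v_p(a_\mu)\le j$. Define the monomial submodule $L_j'\subset F$ in the same way. In the next lemma we regard them over ℚ.

**Lemma 6.3.** *Every $L_j$ is generated in degrees $\le Y^{2^N}+d$.*

*Proof.* List the monomials of degree $d$ as $\mu_1,\mu_2,\dots$. For each $j$, let $(J_{ij})_i$ consist of the ideals $(L_j+(\mu_1,\dots,\mu_{i-1})):\mu_i$, followed by the $n$ components of $L'_j$. It suffices to show that all $J_{ij}$ are generated in degrees $\le Y^{2^N}$. To see this, assign to each monomial of $L_j$ the first $\mu_i$ that divides it.

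The same assignment gives
$$\sum_iH_{S/J_{ij}}(t)=H_{S/L_j}(t+d)+H_{F/L_j'}(t+d).$$
For $j=\infty$ the right side is $\binom{t+d+N}{N}$, so Lemma 2.1 applies to the $J_{i\infty}$. Moreover,
$$w(t+d)=\sum_{(J',J)}\big(H_{S/J'}(t)-H_{S/J}(t)\big).\tag{7}$$
Here $(J',J)=(J_{ij},J_{i\infty})$, and the sum runs over the finitely many $(i,j)$ with $J'\subsetneq J$.

Let $\delta_0$ count the pairs with $J'=0$. By (7), $\delta_0=e_0$. For $k\ge1$ put $\delta_k=\sum|b_k(J')-b_k(J)|$. We have
$$\Big|\tbinom{b'+1}{r+1}-\tbinom{b+1}{r+1}\Big|\le|b'-b|\max(b,b')^r.$$
So (1) and (7) give
$$\sum\big(b_k(J')-b_k(J)\big)\le|e_k|+\sum_{c=1}^{k-1}\delta_c(\delta_c+\beta_c)^{k-c}.$$

Suppose a pair contributes nothing to $\delta_0,\dots,\delta_{k-1}$. Then $e_c(J/J')=0$ for $c<k$, and hence $b_k(J')-b_k(J)=e_k(J/J')\ge0$. So at most $\sum_{c<k}\delta_c$ terms on the left are negative, and each is at least $-\beta_k$. Thus
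$$\delta_k\le|e_k|+\sum_{c=1}^{k-1}\delta_c(\delta_c+\beta_c)^{k-c}+2\beta_k\sum_{c=0}^{k-1}\delta_c.$$
By induction $\delta_k\le Y^{2^k}/8$. Indeed, using $2^c(k-c+1)\le2^k$, the three terms are at most $\frac1{32}$, $\frac1{24}$ and $\frac1{32}$ times $Y^{2^k}$.

Hence $b_N(J')\le Y^{2^N}$ for every pair. For $t\ge Y^{2^N}$, both $w(t+d)$ and every $H_{S/J}(t)$ agree with their polynomials. So (7) forces equality in (G) for every $J'$, and (G) finishes the proof. ∎

**Proof of Theorem C.** Put $T=\lceil Y^{2^N}\rceil+d$. Given a monomial $\mu$, form $\mu'$ by lowering every exponent above $T$ to $T$. By Lemma 6.3, $\mu\in L_j$ exactly when $\mu'\in L_j$, for all $p$ and $j$. So $a_\mu=a_{\mu'}$. Triangular bases of the lattices $I_t$ for $t\le(N+1)T$ therefore form a strong Gröbner basis.

Take these bases in Hermite normal form, and let $\Delta$ be the bound (6). The product of the pivots divides a nonzero minor, so all entries in pivot positions are at most $\Delta$. By Cramer's rule the other entries have absolute value at most $(t+1)^N\Delta^2$. This gives the height bound. Hermite normal forms are computable in polynomial time [KB]. Given the order on the monomials involved, this gives the time bound. ∎

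## 7. The lower bounds in Theorems B and D

We use reversible counter systems, following [MM, Y]. Yap uses two variables to square a count. We cube a count with three variables. Over ℤ we square it with only one, because a single exponent of the prime $2$ can serve, at different scales, as the second counter on all levels.

A *counter system* has finitely many states and transitions $q\xrightarrow{v}q'$, with $v$ an integer vector. A *position* is a pair $(q,u)$ with $u\ge0$ an integer vector. The positions $(q,u)$ and $(q',u+v)$ are joined by an undirected edge. We denote a coordinate and its unit vector by the same letter.

A *gadget* is a counter system with two end states, in and out, and some *private* coordinates. Let $u\ge0$ and $v$ vanish on the private coordinates. The gadget *simulates $v$ at $u$* if:

- the component of $(\mathrm{in},u)$ is finite, and its positions at end states are exactly $(\mathrm{in},u)$ and, if $u+v\ge0$, $(\mathrm{out},u+v)$;
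- the symmetric statement holds for $(\mathrm{out},u)$ and $(\mathrm{in},u-v)$.

A transition labelled $v$ may be replaced by a copy of a gadget that simulates $v$ at all positions reached at its ends. This preserves finiteness and the set of positions reached in the old states. Copies may share private coordinates, since these vanish on every entry and exit.

We construct gadgets $G_j(v)$ that simulate $B_jv$. Let $G_0(v)$ be the single transition $B_0v$. In the steps below, $B=B_{j-1}$, and a label written $B\cdot v'$ stands for a copy of $G_{j-1}(v')$. When starting from in, put $u^0=u$. When starting from out, put $u^0=u-B_jv$.

**Squaring: $B_j=B^2$.** Fix a non-private coordinate $t$. For $k$ successive squarings choose scales $a_k=1$ and $a_{j-1}=4B_{j-1}a_j$. With a new private coordinate $x$, let $G_j(v)$ be
$$\mathrm{in}\xrightarrow{B\cdot x}q,\qquad q\xrightarrow{a_jt-x}q'\xrightarrow{B\cdot v}q,\qquad q\xrightarrow{B\cdot(-a_jt)}\mathrm{out}.$$
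We claim that it simulates $B^2v$ at every $u$ with
$$u_t+2B_j|v_t|<a_j.\tag{8}$$

First treat the inner gadgets as transitions. After $i$ net turns of the loop, the vector at $q$ is
$$u^0+iBv+(B-i)x+ia_jt.$$
By (8), $u^0_t+iBv_t<a_j$ for $-1\le i\le B$. The coordinate $t$ therefore forbids $i=-1$, and permits the move to out only for $i=B$. The coordinate $x$ forbids $i>B$, and permits the move to in only for $i=0$. If both end vectors are nonnegative, so is the whole path, by convexity.

At these positions the $t$-coordinate is less than $(B+1)a_j$, and each inner label has $|v'_t|\le a_j$. So the inner gadgets satisfy (8), and the claim follows by induction.

**Cubing: $B_j=B^3$.** With new private coordinates $x,y,z$, let $G_j(v)$ be
$$\mathrm{in}\xrightarrow{B\cdot(x+z)}q,\quad q\xrightarrow{x-z}q'\xrightarrow{B\cdot(y-x)}q,\quad q\xrightarrow{x-y}q''\xrightarrow{B\cdot v}q,\quad q\xrightarrow{B\cdot(-2x)}\mathrm{out}.$$
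If squarings precede this step, we use it only with $u_t=v_t=0$, so that (8) holds.

After $i$ net turns of the first loop and $r$ of the second, the vector at $q$ is
$$u^0+rBv+(B+i-iB+r)x+(iB-r)y+(B-i)z.$$
The three new coordinates sum to $2B$, so the component is finite. The move to in forces $i=r=0$. The move to out forces $i=B$ and $r=B^2$. If both end vectors are nonnegative, a path is obtained by alternating one turn of the first loop with $B$ turns of the second. So $G_j(v)$ simulates $B^3v$.

**The ideals.** Let $d\ge4^N$ and $B_0=\lfloor d/4\rfloor$. Perform $k$ squarings and then $l$ cubings, where $k+3l+3\le N$. Take $v$ to be the unit vector of one further coordinate $o$. The gadget has $s+1$ states, where $s=3^k4^l\le d/2$. Put $B^*=B_0^{2^k3^l}$. The component $\mathcal C$ of $(\mathrm{in},0)$ is finite. Its positions at end states are $(\mathrm{in},0)$ and $(\mathrm{out},B^*o)$.

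Represent the states by distinct monomials $m_q$ of degree $s$ in two variables. Represent the coordinate $t$ by the integer $2$, and every other coordinate by a variable. A vector $u\ge0$ thus gives a term $X^u$.

Take the ideal generated by $m_{\rm out}$ and the binomials $m_qX^{v^-}-m_{q'}X^{v^+}$, one for each transition. Here $v^\pm$ are the positive and negative parts of its label. The generators have degree at most $s+2B_0\le d$. The path from in to out shows that $m_{\rm in}$ lies in the ideal.

**Over a field**, take $k=0$ and $l=\lfloor N/3\rfloor-1$. Let $\chi$ be the linear functional that is $1$ on the monomials of positions in $\mathcal C$ and $0$ on all other monomials. It kills all multiples of the binomials.

Consider a syzygy of $m_{\rm in}$ and the generators. Let $g$ and $g'$ be its coefficients at $m_{\rm in}$ and $m_{\rm out}$. Applying $\chi$ shows that the coefficient of $X_o^{B^*}$ in $g'$ is $-g(0)$. Some syzygy has $g=1$, so every generating set contains one with $g(0)\ne0$. Hence $\sigma_K(N,d)\ge B^*$. This completes Theorem D.

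**Over ℤ**, take $k=N-6$ and $l=1$. Define an additive map $\chi$ to $\mathbb Q/\mathbb Z$ by
$$\chi(m_qX^u)=\sum_{j\ge0:\ (q,\,u+jt)\in\mathcal C}2^{-j-1}$$
for $u_t=0$, and by zero on all other monomials. The formula then holds for all $u\ge0$, because multiplication by $2$ shifts the sum modulo ℤ. Adjacent positions stay adjacent after adding $jt$. So $\chi$ kills all multiples of the binomials.

Now $\chi(m_{\rm in})=\frac12$, while $\chi(g'm_{\rm out})=0$ unless $g'$ contains $X_o^{B^*}$. Every certificate for $m_{\rm in}$ therefore has degree at least $B^*=B_k^3$.

The largest exponent of $2$ in a generator is $B_0a_1=4^{k-1}B_k/B_0$. Since $B_0\ge4^{N-1}$, the height satisfies $h+1\le B_k$. Hence
$$\gamma(N,d)\ge B_k^2=\lfloor d/4\rfloor^{2^{N-5}}.$$
This completes Theorem B. ∎
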